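\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainTheorem}{Theorem}
\renewcommand{\themainTheorem}{\Alph{mainTheorem}}
\newtheorem{mainCorollary}[mainTheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bn}{\mathbf n}
\newcommand{\h}{\mathfrak h}
\newcommand{\En}{\mathsf H}
\newcommand{\In}{\mathsf I}
\newcommand{\tP}{\tilde\Phi}

\title[Global rigidity without quasi-isometric foliations]{Global rigidity for partially hyperbolic abelian actions without quasi-isometric foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

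\begin{abstract}
We consider smooth higher rank $\Z^k$-actions on compact nilmanifolds whose linearization has at most one neutral direction, which is central. We prove that if one element is partially hyperbolic with $1$-dimensional center, then the action is $C^\infty$-conjugate to an affine action. Nothing is assumed about the invariant foliations, the invariant measures or the step of the nilmanifold. On the $2$-step nilmanifolds studied by Sandfeldt, this replaces his quasi-isometry hypothesis by a condition on first homology. That condition is necessary for the conclusion, and it is automatic in dimension at most $6$. The main tool is an entropy argument that compares the Lyapunov exponents of a smooth action with those of an algebraic factor.
\end{abstract}

\maketitle

\section{Introduction}

A smooth action of $\Z^k$ with some hyperbolicity and no rank one factor is expected to be algebraic. For Anosov actions on nilmanifolds this is a theorem of Rodriguez Hertz and Wang \cite{RW}, which builds on work of Fisher, Kalinin and Spatzier \cite{FKS}. Their starting point is the topological conjugacy of Franks and Manning. Partially hyperbolic maps have no such conjugacy in general, and Sandfeldt \cite{San} showed how the higher rank of an action can be used to build one. He considered nilmanifolds $X_\Gamma=\Gamma\backslash G$ with $\dim[G,G]=1$. He proved that a smooth higher rank action on $X_\Gamma$ is smoothly conjugate to an affine action if it contains a partially hyperbolic element $f$ such that
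\begin{enumerate}[label=(\roman*)]
\item the center of $f$ is $1$-dimensional,
\item the stable and unstable leaves of $f$ are quasi-isometrically embedded in the universal cover.
\end{enumerate}
Lee and Sandfeldt \cite{LS} applied these results to actions of lattices.

Hypothesis (ii) is strong. Before the rest of the action is used, it already implies that $f$ fibers over a hyperbolic toral automorphism, with circles as fibers \cite[Theorem 1.1]{San}. It is known to hold in dimension $3$ \cite{BBI,Ham}, by arguments that depend on foliations of codimension one, and Sandfeldt suggests that it may be superfluous. So one may ask:
\begin{center}
\textit{Does a higher rank action force the global geometry of the foliations?}
\end{center}
We show that it does in the homotopy classes of Sandfeldt's affine models and of their analogues of higher step.

\subsection{Global rigidity of partially hyperbolic actions}

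Let $G$ be a simply connected nilpotent Lie group and $\Gamma\le G$ a lattice. A diffeomorphism $g$ of $X_\Gamma$ induces an automorphism $L_g$ of $G$, defined up to inner automorphisms. The \textbf{neutral space} of $L_g$ is the sum of its generalized eigenspaces in $\mathfrak g$ for eigenvalues of modulus one. An action $\alpha$ of $\Z^k$ is \textbf{higher rank} if no finite index subgroup acts through a cyclic group on a non-zero quotient of $H_1(X_\Gamma,\Q)$. As in \cite{San}, partial hyperbolicity is meant in the absolute sense (Section \ref{S:PH}). We consider the following condition on the homotopy class of $\alpha$:
\begin{equation}\tag{N}\label{N}
\text{for some }\bn\in\Z^k\text{, the neutral space of }L_{\alpha^\bn}\text{ is central and has dimension}\le1.
\end{equation}

\begin{mainTheorem}\label{T:A}
Let $\alpha$ be a $C^\infty$ higher rank action of $\Z^k$ on a compact nilmanifold, satisfying \eqref{N}. If some element of $\alpha$ is partially hyperbolic with $1$-dimensional center, then $\alpha$ is $C^\infty$-conjugate to an affine action.
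\end{mainTheorem}

\begin{mainCorollary}\label{C:B}
Suppose that $\dim[G,G]=1$. Let $\alpha$ be a $C^\infty$ higher rank action on $X_\Gamma$ that contains a partially hyperbolic element with $1$-dimensional center. Then $\alpha$ is $C^\infty$-conjugate to an affine action if and only if some element acts hyperbolically on $H_1(X_\Gamma,\R)$. This is always the case if $\dim X_\Gamma\le6$ or $\dim X_\Gamma=8$.
\end{mainCorollary}

\begin{remark}
Hypotheses (i) and (ii) imply that $f$ is hyperbolic on $H_1$ \cite[Theorem 1.1]{San}, so Corollary \ref{C:B} contains the main theorem of \cite{San}. On the $5$-dimensional Heisenberg nilmanifolds, for example, (ii) can simply be deleted.
\end{remark}

\begin{remark}
The case of higher step is left open in \cite{San}. Here is an example. Let $\Z^2$ act on $\R^3$ by totally positive units of a totally real cubic field, and extend this action to the free $3$-step nilpotent group. The joint neutral space is a rational central plane, which is fixed pointwise. Dividing by a rational line in this plane gives an action satisfying \eqref{N}. For this action (ii) fails even in the affine model.
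\end{remark}

\begin{remark}
We do not know whether \eqref{N} can be dropped. When $\dim[G,G]=1$, what remains open is whether a higher rank action with no hyperbolic element on $H_1$ can contain a partially hyperbolic element with $1$-dimensional center. We also do not treat pointwise partial hyperbolicity. The absolute bounds are needed in Lemma \ref{L:arcs}.
\end{remark}

\subsection{An application to centralizers}

The centralizer classification in \cite{San} concerns small perturbations of affine maps. Its rigidity part has the following global version. For derived from Anosov maps of $\mathbb T^3$, a sharper statement is due to Gan, Shi, Xu and Zhang \cite{GSXZ}.

\begin{mainCorollary}\label{C:C}
Let $f\in{\rm Diff}^\infty(X_\Gamma)$ be partially hyperbolic with $1$-dimensional center. Suppose that the neutral space of $L_f$ is central of dimension at most one, and that $f_*$ is irreducible on $H_1(X_\Gamma,\Q)$. Then either $f$ is $C^\infty$-conjugate to an affine map, or the smooth centralizer of $f$ acts on $H_1(X_\Gamma,\Q)$ through a virtually cyclic group.
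\end{mainCorollary}

\subsection{Lyapunov exponents of extensions}

In place of hypothesis (ii) we use the following result, in which $M$ may have any dimension.

\begin{theorem}\label{T:exp}
Let $\rho$ be a higher rank action of $\Z^k$ by automorphisms of a compact nilmanifold $N$, with a hyperbolic element. Let $\alpha$ be a $C^\infty$ action of $\Z^k$ on a closed manifold $M$, and $\Phi:M\to N$ an equivariant H\"older map. Let $\mu$ be an ergodic $\alpha$-invariant measure that projects to Haar measure. Then every Lyapunov exponent of $\rho$ is a Lyapunov exponent of $\mu$, with at least the same multiplicity.
\end{theorem}

The use of such measures goes back to Kalinin and Katok \cite{KK} and to Katok and Rodriguez Hertz \cite{KRH}. They work with $\dim M=\dim N$ and exclude resonant and negatively proportional exponents. Negatively proportional exponents always occur on Heisenberg nilmanifolds. The entropy theory of Brown, Rodriguez Hertz and Wang \cite{BRW} shows in general that each exponent of $\rho$ is positively proportional to an exponent of $\mu$. It gives no information on multiplicities, which are what we need.

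\subsection{Description of proofs}

Divide $G$ by the neutral direction in \eqref{N}. By a theorem of Franks, $\alpha$ is then semiconjugate, by a map $\Phi$, to an Anosov action on a nilmanifold $N$. We lift Haar measure to an ergodic measure $\mu$.

\subsubsection{Step 1} In normal form coordinates, we consider the polynomial maps of a stable manifold that change a coarse component of $\Phi$ by a translation. We show that every translation arises in this way, which proves Theorem \ref{T:exp}. Producing symmetries from a Weyl chamber wall is an idea of Katok and Spatzier \cite{KSp}. Here the dynamics along the wall need not be ergodic or isometric, so we use entropy instead of recurrence. The shape of $\Phi$ on the leaf hardly changes along the wall, while the base point mixes exponentially. So the shape carries little information about the base point. Without symmetries it would carry a definite amount. This comparison of entropies in different directions is inspired by Rudolph \cite{Ru} and by Einsiedler and Lindenstrauss \cite{EL}.

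\subsubsection{Step 2} Counting dimensions, $\mu$ has at most one more exponent than the base. We lift the stable translations of $N$ to measure preserving maps. If the extra exponent were non-zero, these lifts would split the central extension $\Gamma\to\pi_1N$ up to finite index. So the extra exponent vanishes.

\subsubsection{Step 3} Since the exponents are now known, partial hyperbolicity implies that $\Phi$ is injective on every strong leaf in the support of $\mu$. The lifted translations then generate a transitive nilpotent group, which gives a topological conjugacy. The construction of this group follows Sandfeldt \cite{San}, who adapted an idea of Spatzier and Vinhage \cite{SV}. Smoothness is deduced from \cite[Theorem 1.2]{San}, or from \cite{RW} when there is no neutral direction.

\subsection{Outline of paper}

Section \ref{S:back} contains background. Step 1 is carried out in Section \ref{S:sym}, Step 2 in Sections \ref{S:lift} and \ref{S:extra}, and Step 3 in Section \ref{S:global}. The main theorems are proved in Section \ref{S:main}. The appendix contains one lemma on entropy and three algebraic lemmas.

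\section{Background and definitions}\label{S:back}

\subsection{Partially hyperbolic diffeomorphisms}\label{S:PH}

A diffeomorphism $f$ is \textbf{partially hyperbolic} if there are a continuous invariant splitting $E^s\oplus E^c\oplus E^u$, with $E^s,E^u\ne0$, and constants $C,c_s,c_u,\varepsilon>0$ such that for $n\ge0$
\begin{equation}\label{E:PH}
\begin{aligned}
\|Df^n|_{E^c}\|&\le Ce^{c_un},&\|Df^{-n}|_{E^u}\|&\le Ce^{-(c_u+\varepsilon)n},\\
\|Df^{-n}|_{E^c}\|&\le Ce^{c_sn},&\|Df^{n}|_{E^s}\|&\le Ce^{-(c_s+\varepsilon)n}.
\end{aligned}
\end{equation}
The strong foliations are denoted by $W^s$ and $W^u$. The map $f$ is \textbf{accessible} if any two points are joined by a path made of stable and unstable legs. A diffeomorphism commuting with $f$ preserves the splitting. So if $f=\alpha^{\bn_0}$, then \eqref{E:PH} holds, with other constants, for all elements of an open cone around $\bn_0$.

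Suppose that $\dim E^c=1$. A \textbf{center arc} is a $C^1$ arc tangent to $E^c$. By Peano's theorem there is one through every point. We do not assume that it is unique.

\begin{lemma}\label{L:legs}
Let $I$ be a center arc with $y$ in its interior. Every point $y'$ near $y$ is reached from $y$ by moving along $I$, then along $W^s$, then along $W^u$. The lengths of the three legs tend to zero as $y'\to y$. The same holds with $s$ and $u$ exchanged.
\end{lemma}

\begin{proof}
In a chart, write the local leaves as graphs over $E^s(y)$ and $E^u(y)$. The endpoint of the path is a continuous function of the three parameters. Since the bundles are continuous, this function is differentiable at $0$, with invertible derivative. By Brouwer's theorem it maps each neighborhood of $0$ onto a neighborhood of $y$.
\end{proof}

We will use three regularity theorems.

\begin{theorem}[{\cite{RW}}]\label{T:RW}
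A $C^\infty$ higher rank action of $\Z^k$ on a compact nilmanifold with an Anosov element is $C^\infty$-conjugate to an affine action.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{San}}]\label{T:San}
Let $\alpha$ be a $C^\infty$ action of $\Z^k$ on a compact nilmanifold, conjugate by a bi-H\"older map $\mathcal H$ to a higher rank affine action $\alpha_0$. Suppose that some $\alpha^{\bn_0}$ is partially hyperbolic and accessible, and that its center has the dimension of the neutral space of $\alpha_0^{\bn_0}$. Then $\mathcal H$ is a $C^\infty$ diffeomorphism.
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{Wil}}]\label{T:Wil}
Let $f$ be partially hyperbolic and accessible. If $u$ is a continuous real function and $u\circ f-u$ is H\"older, then $u$ is H\"older.
\end{theorem}

\subsection{Nilmanifolds and higher rank actions}

Most of the paper takes place in the following setting.
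\begin{enumerate}[label=(S)]
\item\label{S} $N=\Lambda\backslash H$ is a compact nilmanifold with Haar measure $m$. The action $\rho:\Z^2\to{\rm Aut}(N)$ has no zero Lyapunov exponent, and $\rho^\bn$ is ergodic for all $\bn\ne0$. The action $\alpha$ is a $C^\infty$ action of $\Z^2$ on a closed manifold $M$. The map $\Phi:M\to N$ is $\theta$-H\"older and $\Phi\alpha^\bn=\rho^\bn\Phi$. The measure $\mu$ is $\alpha$-invariant and ergodic, and $\Phi_*\mu=m$.
\end{enumerate}
We identify $H$ with its Lie algebra $\h$ by the exponential map, and regard Lyapunov exponents as linear functionals on $\R^2$. A \textbf{coarse exponent} $\chi$ is a class of positively proportional exponents. We use the same letter for a fixed representative, and write $H^\chi$ for the corresponding subgroup. For $b\in\R^2$, let $H^s_b$ be the subgroup corresponding to the exponents that are negative at $b$. For $b\in\Z^2$, the entropy of $\rho^b$ is $h_0(b)=-\log|\det\rho^b|_{\h^s_b}|$.

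Suppose that a $\rho$-invariant subalgebra is a direct sum of subalgebras, each of which is a sum of its Lyapunov spaces. By induction on the step, its group is then diffeomorphic, by multiplication, to the product of their groups in any order. We use this without further mention.

By Gorodnik and Spatzier \cite[Theorem 1.1]{GS}, there are $C,c>0$ such that
\begin{equation}\label{E:mix}
\Big|\int F\cdot(F'\circ\rho^\bn)\,dm-\int F\,dm\int F'\,dm\Big|\le Ce^{-c|\bn|}\|F\|_{\rm Lip}\|F'\|_{\rm Lip}.
\end{equation}

\begin{lemma}\label{L:erg}
For every $a\in\R^2\setminus0$, the group $H^s_a$ acts ergodically on $(N,m)$.
\end{lemma}

\begin{proof}
Otherwise, by Green's criterion, its image in the maximal toral factor is not dense. So $\rho$ has a toral factor on which no exponent is negative at $a$. These exponents sum to zero, so they all vanish at $a$. Non-zero integer points very close to $\R a$ then act on this factor with eigenvalues very close to the unit circle. By Kronecker's theorem these eigenvalues are roots of unity, which contradicts ergodicity.
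\end{proof}

\begin{remark}\label{R:plane}
Consider a higher rank action of $\Z^k$ and an eigencharacter $\zeta$ on $H_1$. The group $\{\bn:\zeta(\bn)\text{ is a root of unity}\}$ has corank at least two. Indeed, otherwise the irreducible rational quotient containing $\zeta$ would be a rank one factor. A generic rational plane meets all these groups trivially, so its non-zero integer points act ergodically. We may also require that finitely many given functionals have distinct restrictions to the plane, and that the plane meets a given open cone. In particular, passing to an ergodic component, it suffices to prove Theorem \ref{T:exp} under \ref{S}.
\end{remark}

Now let $\alpha$ be as in Theorem \ref{T:A}, and let $G^c$ be the central subgroup given by \eqref{N}. If it is non-trivial, it is the eigenline of a simple eigenvalue $\pm1$. It is therefore rational, and invariant under every $L_{\alpha^\bn}$. It lies in $[G,G]$, since otherwise $H_1$ would have a $1$-dimensional invariant quotient. Let $\pi:G\to H=G/G^c$ be the projection, and put $\Lambda=\pi(\Gamma)$ and $\Gamma^c=\Gamma\cap G^c$.

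\begin{lemma}\label{L:setup}
There is a H\"older surjection $\Phi:X_\Gamma\to N$ with a lift $\tP:G\to H$ satisfying $\tP(\gamma x)=\pi(\gamma)\tP(x)$ for $\gamma\in\Gamma$, such that every $\alpha^\bn$ covers an affine map of $N$. Moreover, \ref{S} holds for some measure $\mu$ and some subgroup $\Z^2\le\Z^k$ that contains a partially hyperbolic element with $1$-dimensional center.
\end{lemma}

\begin{proof}
Let $\tilde g$ be a lift of the element in \eqref{N}. It induces a hyperbolic automorphism $L$ of $H$. By Franks \cite{Fr}, there is a unique equivariant continuous $\tP$ with $\tP\tilde g=L\tP$. It is at bounded distance from $\pi$, so it is onto. It is H\"older, because points at distance $r$ stay close for a time comparable to $|\log r|$, and $L$ is hyperbolic.

Let $\tilde h$ be a lift of any element of the action, inducing the automorphism $B$ of $H$. Then $\Psi=B^{-1}\tP\tilde h$ is equivariant, and $\Psi\tilde g=(L\Psi)\gamma$ for some $\gamma\in\Lambda$. Since $L$ is hyperbolic, we can write $\gamma=L(u)^{-1}u$. Uniqueness gives $\Psi=\tP u$, so $\tilde h$ covers an affine map.

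These affine maps permute the finitely many fixed points of $L$ in $N$. So a finite index subgroup acts by automorphisms. Choose $\Z^2$ in it by Remark \ref{R:plane}. The measures projecting to $m$ form a non-empty compact convex invariant set, so one of them is invariant. Let $\mu$ be a typical ergodic component of it.
\end{proof}

\subsection{Stable manifolds and normal forms}\label{S:NF}

Assume \ref{S}. We call $b\in\Z^2$ \textbf{regular} if no non-zero exponent of $\mu$ or $\rho$ vanishes at $b$. The kernels of these exponents cut $\R^2$ into Weyl chambers. We use the following facts from \cite{BRW}.
\begin{itemize}
\item The Pesin stable manifolds $W^s_b(x)$ of $\alpha^b$ depend only on the chamber of $b$.
\item If $\chi(b)<0$, then $W^s_b(x)$ contains the coarse manifold $W^\chi(x)$. It is tangent to the coarse Lyapunov space $E^\chi(x)$, and is contracted by each $\alpha^\bn$ with $\chi(\bn)<0$.
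\item Suppose that $h_\mu(\alpha^b)$ equals the sum of the moduli of the negative exponents of $\alpha^b$. Then $\mu$ has absolutely continuous conditional measures on each $W^\chi$ with $\chi(b)<0$. This combines the product formula \cite[Corollary 13.2]{BRW} with the equality case of the leafwise Ruelle inequality.
\end{itemize}

Let $\Phi_x:W^s_b(x)\to H$ be the continuous map with $\Phi_x(x)=e$ and $\Phi(y)=\Phi(x)\Phi_x(y)$. It takes values in $H^s_b$, it maps $W^\chi(x)$ into $H^\chi$, and
\begin{equation}\label{E:equiv}
\Phi_{\alpha^\bn x}\circ\alpha^\bn=\rho^\bn\circ\Phi_x,\qquad\Phi_y=\Phi_x(y)^{-1}\Phi_x.
\end{equation}

Fix a regular $b$. Let $-w_i$ be the distinct negative exponents of $\alpha^b$, and let $V=\bigoplus V_i$, where $\dim V_i$ is the multiplicity of $-w_i$. Give the coordinates on $V_i$ the weight $w_i$. Let $P$ be the group of polynomial diffeomorphisms of $V$ whose $V_i$-component has weighted degree at most $w_i$ for each $i$. Let $P_0$ be the stabilizer of $0$.

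The Lie group $P$ acts faithfully, by $q^*F=F\circ q$, on the space $\mathcal V$ of polynomials of weighted degree at most $\max w_i$. This space is graded by weighted degree. Let the norm of an operator on $\mathcal V$ be the sum of the norms of its blocks, and put
\[
\ell(q)=\log\max\big(\|q^*\|,\|(q^{-1})^*\|\big).
\]
Then $\ell(qq')\le\ell(q)+\ell(q')$. Let $\Delta\in P_0$ multiply $V_i$ by $e^{w_i}$. Since $q^*$ does not increase weighted degree,
\begin{equation}\label{E:conj}
\ell(\Delta^{-t}q\Delta^t)\le\ell(q)\qquad\text{for }t\ge0.
\end{equation}

\begin{theorem}[Kalinin--Sadovskaya {\cite[Theorem 2.5 and Corollary 2.4]{KS}}]\label{T:NF}
There is a measurable family of $C^\infty$ diffeomorphisms $\kappa_x:V\to W^s_b(x)$, defined on an invariant conull set, with the following properties. We have $\kappa_x(0)=x$, and $D_0\kappa_x$ maps each $\bigoplus_{w_i\ge w}V_i$ to the corresponding fast Lyapunov subspace. Moreover:
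\begin{enumerate}[label=(\roman*)]
\item $A(\bn,x):=\kappa_{\alpha^\bn x}^{-1}\alpha^\bn\kappa_x$ belongs to $P_0$ for all $\bn\in\Z^2$;
\item $\kappa_y^{-1}\kappa_x\in P$ for $y\in W^s_b(x)$;
\item $\ell(A(b,x))$ is bounded.
\end{enumerate}
\end{theorem}

In \cite{KS} the map is assumed to be ergodic. The construction there is orbitwise and needs only constant exponents and multiplicities, which we have. The coefficients of $A(b,x)$ obtained there are tempered. To get (iii), precompose $\kappa_x$ with a small homothety whose ratio varies slowly along orbits.

\begin{lemma}\label{L:track}
As $t\to\infty$, $\frac1t\ell(A(tb,x)\Delta^t)\to0$ almost everywhere and in $L^1$.
\end{lemma}

\begin{proof}
Order the monomials lexicographically by their degrees in the spaces $V_i$. The bounded cocycle $A(tb,x)^*$ is then block triangular. Its diagonal blocks are tensor products of symmetric powers of the diagonal blocks of the derivative. So a block of weighted degree $w$ has the single exponent $-w$.

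The component of $A(tb,x)^*$ with values in degree $w$ factors through the quotient of $\mathcal V$ by the lower degrees. On that quotient all exponents are at most $-w$. Hence $(A(tb,x)\Delta^t)^*$ has norm $e^{o(t)}$. Its determinant is $e^{o(t)}$, so its inverse also has norm $e^{o(t)}$. Convergence in $L^1$ follows from (iii).
\end{proof}

\section{Symmetries of the semiconjugacy along stable manifolds}\label{S:sym}

Assume \ref{S}, and fix a coarse exponent $\chi$ of $\rho$. Choose a chamber on which $\chi<0$ and which is bounded by a ray $\R_+a_0\subset\ker\chi$. Choose $b$ in this chamber and use the notation of Section \ref{S:NF}.

Write $V=\bar V\oplus V'$, where $\bar V$ corresponds to the exponents of $\mu$ in the class $\chi$. For now $\bar V=0$ is allowed. Let $w'$ be the least weight in $V'$. We take $b$ so close to $\R_+a_0$ that $\theta w'>|\lambda(b)|$ for all exponents $\lambda$ of $\mu$ or $\rho$ in the class $\chi$. Then $P$ acts on $V/V'=\bar V$. We mark the corresponding objects on $\bar V$ by bars, except that we keep the letter $\ell$. Both \eqref{E:conj} and Lemma \ref{L:track} hold on $\bar V$.

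The subgroup $H^s_{a_0}$ is normal in $H^s_b$, with quotient $H^\chi$. Let $\phi_x:W^s_b(x)\to H^\chi$ be the projection of $\Phi_x$.

We claim that $\phi_x\kappa_x(u)$ depends only on $u$ modulo $V'$. Let $u-u'\in V'$. By Lemma \ref{L:track}, $|A(tb,x)u-A(tb,x)u'|\le e^{-w't+o(t)}$. By recurrence, there are arbitrarily large $t$ for which $\kappa_{\alpha^{tb}x}$ has a fixed Lipschitz constant near $0$. For such $t$,
\[
\big|\rho^{tb}\big(\phi_x(\kappa_xu)^{-1}\phi_x(\kappa_xu')\big)\big|\le e^{-\theta w't+o(t)}.
\]
The claim follows from the choice of $b$.

So $\phi_x\kappa_x$ defines an element $\psi(x)$ of the Polish space $\mathcal Y=C(\bar V,H^\chi)$. By \eqref{E:equiv},
\begin{equation}\label{E:psi}
\psi(\alpha^\bn x)=\rho^\bn\circ\psi(x)\circ\bar A(\bn,x)^{-1}.
\end{equation}
Define
\[
Q_x=\{q\in\bar P:\ \psi(x)\circ q=\tau_x(q)\,\psi(x)\text{ for some }\tau_x(q)\in H^\chi\}.
\]
This is a closed subgroup of $\bar P$, depending measurably on $x$. The map $\tau_x(q)=\psi(x)(q(0))$ is a continuous homomorphism.

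\begin{proposition}\label{P:sym}
For almost every $x$, the homomorphism $\tau_x:Q_x\to H^\chi$ is onto.
\end{proposition}

\subsection{Approximation of the shape}

\begin{lemma}\label{L:approx}
For each $C_1$ there are a constant $C_2$ and measurable maps $\psi^{(n)}:M\to\mathcal Y$, taking at most $e^{C_2n}$ values, such that
\[
\mu\big\{x:\ |\psi(x)(u)-\psi^{(n)}(x)(u)|\le e^{-C_1n}\text{ whenever }|u|\le e^{C_1n}\big\}\to1 .
\]
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space. We choose large integers $C_3,r,C_4$, in this order. Put $t=C_3n$, $y=\alpha^{tb}x$ and $\bar A=\bar A(tb,x)$. Then $\psi(x)(u)=\rho^{-tb}\psi(y)(\bar Au)$.

Let $c>0$ be less than all the weights. On a set of measure tending to one, the coefficients of $\bar A$ are at most $e^{-ct}$, and the $C^{r+1}$ norm of $\kappa_y$ on the unit ball is at most $n$. If $C_3$ is large, $\bar A$ then maps the ball of radius $e^{C_1n}$ into the ball of radius $e^{-ct/2}$.

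Divide this set into classes according to the coefficients of $\bar A$ and the $r$-jet of $\kappa_y$ at $0$, recorded with precision $e^{-C_4n}$. There are $e^{O(n)}$ classes. Let $x,x'$ lie in one class and let $|u|\le e^{C_1n}$. By Taylor's formula,
\[
d(y,y')+d(\kappa_y\bar Au,\kappa_{y'}\bar A'u)\le e^{o(n)}\big(e^{-crt/2}+e^{(dC_1-C_4)n}\big),
\]
where $d$ in the exponent bounds the degrees in $\bar P$. Since $\Phi$ is H\"older, $|\psi(y)(\bar Au)-\psi(y')(\bar A'u)|$ is at most a constant times the $\theta$-th power of this quantity. The map $\rho^{-tb}$ has norm at most $e^{Ct}$, with $C$ independent of $r$. So for large $r$ and $C_4$ we get $|\psi(x)(u)-\psi(x')(u)|\le e^{-C_1n}$. Let $\psi^{(n)}$ be the value of $\psi$ at a chosen point of each class.
\end{proof}

\subsection{Random frames}

We write $\En$, $\In$ and $\mathsf D$ for entropy, mutual information and Kullback--Leibler divergence. We use their chain rules, Fano's inequality, and the bound
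\begin{equation}\label{E:KL}
\In(X;Y)\le\mathbb E\,\mathsf D\big({\rm law}(Y\mid X)\,\|\,\sigma\big),
\end{equation}
valid for every probability measure $\sigma$; see \cite{Gray}.

The set $\{\ell\le R\}\subset\bar P_0$ has left Haar measure $e^{O(R)}$. Indeed, a subset of it that is $1$-separated for a left invariant metric on the linear group is $e^{-O(R)}$-separated in the matrix norm. So for large $\beta$ there is a probability measure $\nu$ on $\bar P_0$ with density proportional to $e^{-\beta\ell}$, and $\int\ell\,d\nu<\infty$. Since $\ell$ is subadditive, the left translates of $\nu$ satisfy
\begin{equation}\label{E:noise}
\mathsf D(q_*\nu\,\|\,q'_*\nu)\le\beta\,\ell(q'^{-1}q).
\end{equation}

Fix a large integer $T$, and put $g=\alpha^{Tb}$ and $h=Th_0(b)$. Let $\xi$ be a finite Borel partition of $N$ whose diameter is small depending on $T$. By the definition of covering dimension, we can choose it so that every small enough set meets at most $1+\dim N$ atoms. We regard $\xi$ as a partition of $M$, and write $\xi_i^j=\bigvee_{l=i}^jg^{-l}\xi$.

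Consider the product of $(M,\mu,g)$ with the shift on $(\bar P_0^\Z,\nu^\Z)$. On it we have the stationary process $\psi_i=\psi(g^ix)\circ p_i$. Let $\mathcal Z$ be the invariant $\sigma$-algebra that it generates. We estimate the relative entropy $h(\xi\mid\mathcal Z)$ from both sides. Put
\[
e_T=\beta\int\ell\,d\nu+\beta\int\ell\big(\bar A(Tb,x)\bar\Delta^T\big)\,d\mu .
\]
By Lemma \ref{L:track}, $e_T=o(T)$.

\begin{lemma}\label{L:lower}
$h(\xi\mid\mathcal Z)\ge h-e_T$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a finite partition of $\mathcal Y$ whose boundaries are null for the law of $\psi_0$. Let $\zeta_i$ be the atom containing $\psi_i$. An increasing sequence of such partitions generates the Borel sets. So it suffices to prove that
\begin{equation}\label{E:goal}
\lim_{n\to\infty}\tfrac1n\En(\xi_0^{n-1}\mid\zeta_0^{n-1})\ge h-e_T.
\end{equation}
Fix $J\in\mathbb N$ and $\delta\in(0,1)$. The constants $C,C_1,C_2$ below may depend on $T$, but not on $J$, $\delta$ or $n$. The terms $O(1)$ and $o(n)$ may depend on everything except $n$.

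\emph{Independent rows.} Choose constants $1\ll K_1\ll\dots\ll K_J$, depending only on $J$ and $T$. Then choose $a\in\Z^2$ in the chamber of $b$ with $K_J|\chi(a)|\le\delta|a|$. Put $a_j=\lceil K_jn/|a|\rceil a$, so that $|\chi(a_j)|\le\delta n+O(1)$.

Let $x$ have law $\mu$. For $0\le i<n$ and $1\le j\le J$, let $p_{ij}$ have law $\nu$, with all these variables independent. Put $x_{ij}=g^i\alpha^{a_j}x$ and $\psi_{ij}=\psi(x_{ij})\circ p_{ij}$. Let $\xi_{ij}$ and $\zeta_{ij}$ be the atoms containing $x_{ij}$ and $\psi_{ij}$. For each $j$, the row $(\xi_{ij},\zeta_{ij})_i$ has the law of $(\xi_0^{n-1},\zeta_0^{n-1})$. Write $\vec\xi$ and $\vec\zeta$ for the full arrays.

Each atom of $\xi_0^{n-1}$ in $N$ lies in a Bowen ball of $\rho^{Tb}$. So its indicator is bounded by a function $F:N\to[0,1]$ with $\|F\|_{\rm Lip}\le e^{Cn}$ and $\int F\,dm\le Ce^{-nh}$. For such functions $F_l$, the product $\prod_{l<j}F_l\circ\rho^{a_l}$ has Lipschitz norm $O(1)e^{C(K_{j-1}+1)n}$. If the $K_j$ grow fast enough, then \eqref{E:mix}, applied successively, shows that each value of $\vec\xi$ has probability $O(1)e^{-Jnh}$. Hence
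\begin{equation}\label{E:rows}
\En(\vec\xi)\ge Jnh-O(1).
\end{equation}

\emph{The frames.} By \eqref{E:psi},
\begin{equation}\label{E:frames}
\psi_{ij}=\rho^{a_j+iTb}\circ\psi(x)\circ q_{ij},\qquad q_{ij}=\bar A(a_j,x)^{-1}\bar A(iTb,x_{0j})^{-1}p_{ij}.
\end{equation}
The element $\alpha^a$ contracts $W^s_b$. So with probability tending to one, $A(a_j,x)$ maps the unit ball into itself, and then $\|\bar A(a_j,x)^*\|\le C$. By Oseledets' theorem and the triangular form in Lemma \ref{L:track}, with probability tending to one we also have
\[
\big|\log|\det\bar A(a_j,x)^*|\big|\le C|\chi(a_j)|+o(n).
\]
By Cramer's rule, the event $\ell(\bar A(a_j,x))\le C\delta n$ therefore has probability tending to one. Define $\hat q_{ij}$ like $q_{ij}$, but with $\bar A(a_j,x)$ replaced by the identity outside this event.

Given $x$, the variable $\hat q_{0j}$ is a left translate of $p_{0j}$, and
\[
\hat q_{i+1,j}=\hat q_{ij}\,p_{ij}^{-1}\,\bar A(Tb,x_{ij})^{-1}p_{i+1,j}.
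\]
Apply \eqref{E:KL}, taking for $\sigma$ the law of $J$ independent Markov chains with initial law $\nu$ and transitions $q\mapsto(q\bar\Delta^T)_*\nu$. By \eqref{E:noise}, the first term of each row contributes at most $\beta C\delta n$ to the divergence. By \eqref{E:noise} and \eqref{E:conj}, each transition contributes at most
\[
\beta\,\ell\big(\bar\Delta^{-T}p_{ij}^{-1}\bar A(Tb,x_{ij})^{-1}\big)\le\beta\,\ell(p_{ij})+\beta\,\ell\big(\bar A(Tb,x_{ij})\bar\Delta^T\big).
\]
The right side has expectation $e_T$. Hence
\begin{equation}\label{E:info}
\In\big(x;(\hat q_{ij})\big)\le Jn(e_T+C\delta)+O(1).
\end{equation}

\emph{Conclusion.} With probability tending to one, uniformly in $i$ and $j$, we have $\hat q_{ij}=q_{ij}$ and $\ell(q_{ij})\le Cn$. Also, $\rho^{a_j+iTb}$ has norm at most $e^{Cn}$ on $H^\chi$ for large $n$. Choose $C_1$ large in terms of $C$, and let $\psi^{(n)}$ be given by Lemma \ref{L:approx}. In \eqref{E:frames}, replace $\psi(x)$ by $\psi^{(n)}(x)$ and $q_{ij}$ by $\hat q_{ij}$. With probability tending to one, this changes $\psi_{ij}$ by at most $e^{-n}$ on the ball of radius $n$.

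The law of $\psi_{ij}$ is fixed, and $\zeta$ has null boundaries. So $\psi^{(n)}(x)$ and $\hat q_{ij}$ determine $\zeta_{ij}$ with an error probability that tends to zero uniformly in $i,j$. By Fano's inequality, $\En(\vec\zeta\mid\psi^{(n)}(x),(\hat q_{ij}))=o(n)$. Together with \eqref{E:info}, this gives
\[
\In(x;\vec\zeta)\le C_2n+Jn(e_T+C\delta)+o(n).
\]
Since $\vec\xi$ is a function of $x$, \eqref{E:rows} gives
\[
J\,\En(\xi_0^{n-1}\mid\zeta_0^{n-1})\ge\En(\vec\xi\mid\vec\zeta)\ge\En(\vec\xi)-\In(x;\vec\zeta)\ge Jn(h-e_T-C\delta)-C_2n-o(n).
\]
Divide by $Jn$. Let $n\to\infty$, and then $J\to\infty$ and $\delta\to0$. This proves \eqref{E:goal}.
\end{proof}

Let $E$ be the set of $x$ for which $\tau_x$ is not onto. Let $c_0>0$ be less than the slowest contraction rate of $\rho^b$ on $H^s_b$.

\begin{lemma}\label{L:upper}
$h(\xi\mid\mathcal Z)\le h-Tc_0\,\mu(E)+\log(1+\dim N)$.
\end{lemma}

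\begin{proof}
Both sides are affine under the ergodic decomposition of $\mu$ for $g$. So we may work with one ergodic component. By Lemma \ref{L:ent}, there is a partition $\eta$ subordinate to $W^s_b$ such that
\[
h(\xi\mid\mathcal Z)=\lim\tfrac1n\En(\xi_{-n}^{-1}\mid\eta\vee\mathcal Z).
\]
Consider the conditional measure on the atom of $\eta\vee\mathcal Z$ through a typical point $(x,p)$. Almost every $(y,p')$ for this measure satisfies $y\in W^s_b(x)$ and $\psi(y)\circ p_0'=\psi(x)\circ p_0$. By \eqref{E:equiv} and Theorem \ref{T:NF}(ii), $\psi(y)=\phi_x(y)^{-1}\psi(x)\circ q$ for some $q\in\bar P$. Hence $qp_0'p_0^{-1}\in Q_x$, and its image under $\tau_x$ is $\phi_x(y)$.

So $\Phi_x(y)$ lies in the preimage $S_x\subset H^s_b$ of $\tau_x(Q_x)$. This is an immersed Lie subgroup with countably many components. It has positive codimension if $x\in E$. For any $\delta>0$, there is a finite union $Y\subset S_x$ of compact pieces of submanifolds that carries all but $\delta$ of the conditional distribution of $\Phi_x(y)$.

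Let $B\subset H^s_b$ be a small ball and $B_n=\rho^{nTb}B$. Choose a maximal disjoint family of sets $vB_n$ with $v\in Y$. It has at most ${\rm vol}(YB_n)/{\rm vol}(B_n)$ members, and ${\rm vol}(B_n)=e^{-nh}{\rm vol}(B)$. The volume of $YB_n$ is bounded, and it is $O(e^{-nTc_0})$ if $x\in E$. The sets $vB_nB_n^{-1}$ cover $Y$. The image of each of them in $N$ stays small under $\rho^{-iTb}$ for $1\le i\le n$, so it meets at most $(1+\dim N)^n$ atoms of $\xi_{-n}^{-1}$.

Letting $\delta\to0$, we see that the entropy of $\xi_{-n}^{-1}$ for the conditional measure has upper growth rate at most $h-Tc_0\mathbf 1_E(x)+\log(1+\dim N)$. These entropies are at most $n\log\#\xi$, so we can integrate by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sym}]
By Lemmas \ref{L:lower} and \ref{L:upper}, $Tc_0\,\mu(E)\le e_T+\log(1+\dim N)=o(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exp}]
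We may assume \ref{S}. Regard the Lie algebra of $Q_x$ as an algebra of vector fields on $\bar V$, and let $F_x\subset\bar V$ be the space of their values at $0$. If $X(0)=0$, then $\tau_x(\exp tX)=e$. So $X(0)\mapsto D\tau_x(X)$ is a well defined linear map $F_x\to\h^\chi$. It is onto by Proposition \ref{P:sym}. By \eqref{E:psi}, it intertwines $D_0\bar A(\bn,x)$ with $\rho^\bn$. Thus $\rho|_{\h^\chi}$ is a measurable quotient of the restriction of the derivative cocycle to an invariant subbundle of $E^\chi$. This gives the inequality between multiplicities for the exponents in $\chi$, and $\chi$ was arbitrary.
\end{proof}

\section{Lifted translations}\label{S:lift}

\begin{proposition}\label{P:lift}
Assume \ref{S}. Let $b$ be regular, and suppose that $\dim W^s_b=\dim H^s_b$.
\begin{enumerate}[label=(\roman*)]
\item For almost every $x$, the map $\Phi_x:W^s_b(x)\to H^s_b$ is a homeomorphism with smooth inverse. It restricts to a diffeomorphism $W^\chi(x)\to H^\chi$ whenever $\chi(b)<0$.
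\item The right action of $H^s_b$ defined by $x\cdot v=\Phi_x^{-1}(v)$ preserves $\mu$.
\item There is an invariant conull set $Y$ with the following property. If $x,y\in Y$, $y\in W^s_{\pm b}(x)$ and $\Phi_x(y)=e$, then $x=y$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{T:exp}, the exponents of $\mu$ and of $\rho$ that are negative at $b$ coincide, with multiplicities. By Ruelle's inequality, almost every ergodic component of $\alpha^b$ has entropy exactly $h_0(b)$. So it has zero entropy relative to $N$. Lemma \ref{L:ent}(b), applied to $\alpha^{\pm b}$, gives (iii).

\emph{Coarse manifolds.} Let $\chi(b)<0$, and apply Section \ref{S:sym} to $\chi$. Now $\dim\bar V=\dim H^\chi$, so $F_x=\bar V$ and the $Q_x$-orbit of $0$ is open. On this orbit $\psi(x)$ is an equivariant map of homogeneous spaces, hence a local diffeomorphism. Since $E^\chi(x)$ is transverse to $D_0\kappa_xV'$, the map $\Phi_x:W^\chi(x)\to H^\chi$ is a diffeomorphism near $x$. The neighborhoods on which this holds have a definite size at infinitely many points of a typical orbit, and $\alpha^b$ contracts both sides. By \eqref{E:equiv}, the map is a global diffeomorphism. This defines $x\cdot v$ for $v\in H^\chi$.

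By the entropy equality, the conditional measure on $W^\chi(x)$ has a density $\varrho_x$ with respect to Haar measure on $H^\chi$. Since $\rho^b$ has constant Jacobian, the law of $\varrho_x(v)/\varrho_x(e)$ does not change when $v$ is replaced by $\rho^{b}v$. This ratio tends to $1$ in measure as $v\to e$, so it equals $1$. Hence $H^\chi$ preserves $\mu$.

A word in these coarse subgroups moves points along $W^s_b$ and preserves $\mu$. By (iii), its action depends, modulo null sets, only on its product in $H^s_b$. So $x\cdot v$ is defined for each $v\in H^s_b$ and almost every $x$. It can be chosen jointly measurable, and $\Phi_x(x\cdot v)=v$.

\emph{Polynomiality.} Use the normal forms for $b$, and put $\Theta_x(v)=\kappa_x^{-1}(x\cdot v)$. On each $H^\chi$ this map is smooth, and
\[
\Theta_x=A(tb,x)^{-1}\circ\Theta_{\alpha^{tb}x}\circ\rho^{tb}.
\]
Take times $t\to\infty$ at which the $C^{r+1}$ norm of $\Theta_{\alpha^{tb}x}|_{H^\chi}$ near $e$ is bounded, and replace this map by its Taylor polynomial of degree $r$. On compact sets the error is $O(e^{Ct-c(r+1)t})$, where $C$ and $c$ do not depend on $r$. Fixing $r$ large, we conclude that $\Theta_x|_{H^\chi}$ is a polynomial of bounded degree.

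Choose a basis $X_1,X_2,\dots$ of $\h^s_b$ such that each $X_i$ lies in a coarse space, and $X_1,\dots,X_i$ span the Lie algebra of a normal subgroup $H_i\le H^s_b$. We show by induction that, for almost every $x$, the map $\Theta_x|_{H_i}$ agrees almost everywhere with a polynomial of bounded degree. For $v\in H_{i-1}$ and $u_t=\exp tX_i$, we have almost surely
\[
x\cdot vu_t=(x\cdot v)\cdot u_t=(x\cdot u_t)\cdot(u_t^{-1}vu_t).
\]
Recall Theorem \ref{T:NF}(ii). The second expression shows that $\Theta_x(vu_t)$ is polynomial in $t$ for almost every $v$. The third shows that it is polynomial in $v$ for almost every $t$. The degrees are bounded. Interpolating at generic values of $t$ shows that it is almost everywhere a polynomial in $(v,t)$.

So we may take $\Theta_x:H^s_b\to V$ to be a polynomial. By continuity, $\Phi_x\kappa_x\Theta_x={\rm id}$ everywhere. The image of $\Theta_x$ is open, by invariance of domain. It is closed, because $\Theta_x$ has a continuous left inverse. So $\Theta_x$ is a homeomorphism onto $V$. This proves (i) and (ii).
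\end{proof}

\section{The extra exponent}\label{S:extra}

From now on $\alpha$ is as in Theorem \ref{T:A}, and we use Lemma \ref{L:setup} with $M=X_\Gamma$. In this section $G^c$ is non-trivial, so $\dim M=\dim N+1$. By Theorem \ref{T:exp}, the exponents of $\mu$ are those of $\rho$ together with one more exponent $\lambda$.

Let $\tilde\mu$ be the lift of $\mu$ to $G$. Stable manifolds are simply connected. So a map $x\mapsto x\cdot v$ that moves points along them has a natural lift to $G$. This lift commutes with $\Gamma$ and satisfies $\tP(x\cdot v)=\tP(x)v$.

Let $\hat H$ be the group generated by the coarse subgroups, subject to the relations that hold in the groups $H^s_b$ with $b$ regular. Let $R_\chi\le\hat H$ consist of the words in $H^\chi$ and $H^{-\chi}$ whose product in $H$ is trivial. By Lemma \ref{L:pres}, $R_\chi$ commutes with $H^s_a$ for $a\in\ker\chi$, and the groups $R_\chi$ normally generate the kernel of $\hat H\to H$.

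\begin{proposition}\label{P:zero}
The exponent $\lambda$ is zero.
\end{proposition}

\begin{proof}
Suppose that $\lambda\ne0$. Let $b$ be regular with $\lambda(b)>0$. Then Proposition \ref{P:lift} applies to $b$, and $\mu$ is hyperbolic for $\alpha^b$.

\emph{Finite fibers.} Up to a null set, $M$ is covered by countably many small compact sets $U$ with the following properties. Each $U$ lies in a Pesin block and in the conull sets of Proposition \ref{P:lift}. For $x,y\in U$, the local manifolds $W^s_{b,\rm loc}(x)$ and $W^s_{-b,\rm loc}(y)$ meet at a point $z$ near $x$.

Suppose that $\Phi(y)=\Phi(x)v$ with $v\in H^s_{-b}$ small. Then $\Phi_x(z)=v\Phi_y(z)$ lies in $H^s_b\cap H^s_{-b}=\{e\}$. By Proposition \ref{P:lift}(i), $z=x$. So $y\in W^s_{-b}(x)$ and $\Phi_x(y)=v$. Taking $v=e$, part (iii) shows that $\Phi$ is injective on $U$. The conditional measures of $\mu$ over $N$ are therefore atomic. By ergodicity, almost every fiber has the same number $q$ of atoms, each of mass $1/q$. We shrink $Y$ and the sets $U$ so that they consist of such atoms.

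\emph{Lifts for all chambers.} For $v\in H^s_{-b}$, let $D_v$ be the set of $x\in Y$ for which some $y\in Y\cap W^s_{-b}(x)$ has $\Phi_x(y)=v$. Such a $y$ is unique, and we denote it by $x\cdot v$. As $v\to e$, we have $m(\Phi(U)\cap\Phi(U)v^{-1})\to m(\Phi(U))$. By the previous paragraph, $\mu(D_v)\to1$, and $x\cdot v\to x$ in measure along the leaves. Since $\mu(D_v)=\mu(D_{\rho^{-b}v})$, every $D_v$ is conull. The map $x\mapsto x\cdot v$ is invertible, covers a translation and permutes atoms of equal mass. So it preserves $\mu$.

Thus, for every regular $b$ and either sign of $\lambda(b)$, the group $H^s_b$ acts on $(G,\tilde\mu)$ modulo null sets. These actions preserve $\tilde\mu$, commute with $\Gamma$ and are continuous in measure. The atoms in a fiber of $\tP$ form a discrete set. So we have the following principle:
\begin{enumerate}[label=($*$)]
\item If measure preserving maps $S_j$ commute with $\Gamma$, preserve the fibers of $\tP$ and tend to the identity in measure, then $\mu\{S_j\ne{\rm id}\}\to0$.
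\end{enumerate}
Let $v\in H^\chi$, and consider two chambers on which $\chi<0$. By $(*)$, the measure of the set where the two lifts of $v$ agree tends to $1$ as $v\to e$. This measure is unchanged when $v$ is replaced by $\rho^\bn v$. So the two lifts agree, and $\hat H$ acts on $(G,\tilde\mu)$.

\emph{The relations.} Let $w=v_1\cdots v_r\in R_\chi$. For $t\in[0,1]$, put $w_t=v_1^t\cdots v_r^t\,v_+(t)v_-(t)$, where $v_\pm(t)\in H^{\pm\chi}$ are chosen to make the product in $H$ trivial. This is a continuous path in $R_\chi$ from $e$ to $w$.

Let $0\ne a\in\ker\chi$. The set where $w_s$ and $w_t$ agree is invariant under $H^s_a$. By Lemma \ref{L:erg}, it contains the same number of atoms in almost every fiber of $\Phi$. So its measure lies in $\frac1q\Z$. By $(*)$, it is conull when $s$ is close to $t$. Hence $w$ acts trivially.

It follows that $H$ acts on $(G,\tilde\mu)$, continuously in measure, commuting with $\Gamma$ and covering right translations. Take a jointly measurable version of the action. By Fubini's theorem, for almost every $x$ the orbit $\{x\cdot v\}$ is an essentially invariant section of $\tP$ that passes through atoms. Modulo null sets, these sections form a countable partition of $G$. The group $\Gamma$ permutes them, and $\Gamma^c$ acts on them freely with $q$ orbits. This contradicts Lemma \ref{L:flat}.
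\end{proof}

\section{From typical leaves to a conjugacy}\label{S:global}

Whether or not $G^c$ is trivial, the non-zero exponents of $\mu$ are now exactly those of $\rho$, with multiplicities. So Proposition \ref{P:lift} applies to every regular element. Fix a regular $\bn_0$ such that $f=\alpha^{\bn_0}$ is partially hyperbolic with $1$-dimensional center, and put $L=\rho^{\bn_0}$.

Split $\h=\h^s\oplus\h^c\oplus\h^u$ according to whether the exponents of $L$ are less than $-c_s$, in $[-c_s,c_u]$, or greater than $c_u$. Then $\dim\h^\sigma=\dim E^\sigma$ for $\sigma=s,u$. If $G^c\ne\{e\}$, the zero exponent belongs to $E^c$, and $\h^c=0$. If $G^c=\{e\}$, then $\h^c$ is a line. In that case we replace $f$ by $f^{-1}$ if necessary, so that the exponent $\lambda_c$ of $\h^c$ is positive. In both cases we have subgroups $H^\sigma$ for $\sigma=s,c,u,cs,cu$, with $H^s=H^s_{\bn_0}$ and $H^{cu}=H^s_{-\bn_0}$.

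For almost every $x$, the map $\Phi_x:W^\sigma(x)\to H^\sigma$ is a homeomorphism for $\sigma=s,u$. This is Proposition \ref{P:lift}, except when $\sigma=u$ and $\h^c\ne0$. In that case $\Phi_x^{-1}$ is smooth on $H^{cu}$. Comparing contraction rates shows that it maps $H^u$ into $W^u(x)$. The image is open and closed, so it is the whole leaf.

\subsection{Injectivity on every leaf}

The next argument is a variant of one of Brin \cite{Br}.

\begin{lemma}\label{L:arcs}
The map $\tP$ sends every center arc into a coset $hH^c$.
\end{lemma}

\begin{proof}
Let $I$ be a compact center arc. By \eqref{E:PH}, $f^nI$ has length $O(e^{c_un})$. Cut it into pieces of length at most one. This cuts $I$ into $O(e^{c_un})$ pieces. Across each of them, $\tP$ is multiplied on the right by an element $L^{-n}v$, with $v$ in a fixed compact set.

Write $v=v_uv_{cs}\in H^uH^{cs}$. The exponents of $L$ on $\h^u$ are exponents of $\mu$ on $E^u$, so they are at least $c_u+\varepsilon$. Across each piece, the image of $\tP$ in $H/H^{cs}$ therefore moves by $O(e^{-(c_u+\varepsilon/2)n})$. Summing and letting $n\to\infty$, we see that the endpoints of $I$ have the same image in $H/H^{cs}$. The same argument for $f^{-1}$ applies to $H/H^{cu}$. Finally, $H^{cs}\cap H^{cu}=H^c$.
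\end{proof}

Let $K$ be the support of $\mu$, and $\tilde K\subset G$ its preimage.

\begin{lemma}\label{L:every}
Let $\sigma\in\{s,u\}$. The set $K$ is $W^\sigma$-saturated, and $\Phi_x:W^\sigma(x)\to H^\sigma$ is a homeomorphism for every $x\in K$. The resulting action of $H^\sigma$ on $K$ is continuous and preserves $\mu$.
\end{lemma}

\begin{proof}
We treat $\sigma=u$; the other case is symmetric. Typical leaves are orbits of a measure preserving action, so they lie in $K$. They are dense in $K$. By continuity, $K$ is saturated and $\Phi_x(W^u(x))\subset H^u$ for all $x\in K$.

Suppose that $y\ne y'$ lie on one unstable leaf in $\tilde K$, and that $\tP(y)=\tP(y')$. Take typical points $x_j\to y$. Their unstable leaves also contain points converging to $y'$. By Lemma \ref{L:legs}, $W^u(x_j)$ contains points $y_j\to y$ and $y_j'\to y'$ that are reached from $y$ and $y'$ by a center arc followed by a stable leg. By Lemma \ref{L:arcs}, both $\tP(y_j)$ and $\tP(y'_j)$ lie in $\tP(y)H^{cs}$. They also differ by an element of $H^u$, so they are equal. This contradicts injectivity on $W^u(x_j)$.

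By invariance of domain, $\Phi_x$ is open. By compactness of $K$, the image of the unit sphere of the leaf stays a definite distance from $e$. So the image of the unit ball contains a ball of fixed radius. Applying \eqref{E:equiv} to powers of $f$ shows that $\Phi_x$ is onto. The same compactness shows that $\Phi_x^{-1}(v)$ is continuous in $(x,v)$ for small $v$, and hence for all $v$.
\end{proof}

\subsection{The case without a neutral direction}

\begin{proposition}\label{P:DA}
If $G^c=\{e\}$, then $f$ is Anosov.
\end{proposition}

\begin{proof}
For typical $x\in G$, the orbit $x\cdot H^c$ is a smooth curve in $\tilde K$. The map
\[
\Psi(cvw)=x\cdot c\cdot v\cdot w,\qquad c\in H^c,\ v\in H^s,\ w\in H^u,
\]
is a continuous section of $\tP$. The dimensions of $G$ and $H$ agree, so the image of $\Psi$ is open and closed. Hence $\tP$ is a homeomorphism, with inverse $\Psi$.

Let $X$ span $\h^c$. By Proposition \ref{P:lift}(i), the vector $\frac d{dt}|_{t=0}\,(y\cdot\exp tX)$ is non-zero for almost every $y$. It has exponent $\lambda_c$, so it spans $E^c(y)$. Let $u(y)$ be the logarithm of its length. Then almost everywhere
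\begin{equation}\label{E:cob}
u\circ f-u=\varphi:=\log\|Df|_{E^c}\|-\lambda_c,
\end{equation}
and $\varphi$ is H\"older. For $v\in H^s$, the difference $u(f^ny\cdot L^nv)-u(f^ny)$ tends to zero in measure. So for almost every $y$,
\[
u(y\cdot v)-u(y)=\sum_{n\ge0}\big(\varphi(f^ny)-\varphi(f^n(y\cdot v))\big).
\]
The right side is continuous in $(y,v)$. A similar formula holds for $H^u$, and $u$ is continuous along $x\cdot H^c$. By Fubini's theorem, for typical $x$ the function $u\circ\Psi$ agrees almost everywhere with a continuous function. So $u$ has a continuous version, and \eqref{E:cob} holds everywhere. Therefore $E^c$ is uniformly expanded.
\end{proof}

\subsection{The case with a neutral direction}

Now let $G^c\ne\{e\}$, so that $H=H^sH^u$. Following \cite{San}, consider the free product $\mathcal P=H^s*H^u$ and the kernel $\mathcal P^c$ of $\mathcal P\to H$. The group $\mathcal P$ acts on $\tilde K$ and commutes with $\Gamma$. Its orbits are the accessibility classes. As in Section \ref{S:extra}, every element of $\mathcal P^c$ is joined to $e$ by a path of words of bounded length in $\mathcal P^c$. So the orbits of $\mathcal P^c$ are path connected.

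\begin{lemma}\label{L:acc}
The group $\mathcal P$ acts transitively on $G$. In particular, $K=M$ and $f$ is accessible. Every fiber of $\tP$ is homeomorphic to a line.
\end{lemma}

\begin{proof}
Let $K_0\subset\tilde K$ be the fixed set of $\mathcal P^c$. It is closed and invariant under $\Gamma$ and $\mathcal P$, and $H$ acts on it. Suppose that it is non-empty. Then $\Gamma$ acts on the non-empty set $K_0\cap\tP^{-1}(e)$ by $x\mapsto(\gamma x)\cdot\pi(\gamma)^{-1}$. The subgroup $\Gamma^c$ acts on it freely, properly and cocompactly. This contradicts Lemma \ref{L:flat}, so $K_0$ is empty.

Let $x\in\tilde K$, and let $I$ be a center arc with $x$ in its interior. By Lemma \ref{L:arcs}, $\tP$ is constant on $I$. We claim that every $y\in\tilde K$ near $x$ with $\tP(y)=\tP(x)$ lies on $I$. By Lemma \ref{L:legs} and saturation, $y=x'\cdot v\cdot w$ with $x'\in I\cap\tilde K$, $v\in H^s$ and $w\in H^u$. Applying $\tP$ gives $vw=e$. So $v=w=e$, which proves the claim.

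Every $\mathcal P^c$-orbit contains a non-constant path. By the claim, it contains a center arc. By Lemma \ref{L:legs}, every accessibility class in $\tilde K$ has non-empty interior in $G$. The interior of a class is saturated by both foliations, so each class is open. Hence $\tilde K$ is open and closed, and $\tilde K=G$ is a single class.

The claim now shows that the fibers of $\tP$ are $1$-manifolds. They are orbits of $\mathcal P^c$, so they are connected. They are invariant under $\Gamma^c$, so they are not compact.
\end{proof}

\begin{proposition}\label{P:conj}
There is a $\Gamma$-equivariant homeomorphism $\mathcal H:G\to G$, with $\pi\mathcal H=\tP$, that conjugates the full $\Z^k$-action to an affine action. The induced homeomorphism of $X_\Gamma$ is bi-H\"older.
\end{proposition}

\begin{proof}
\emph{A central flow.} Write $\tilde\mu=\int_H\tilde\mu_h\,dh$, where $\tilde\mu_h$ is a $\Gamma^c$-invariant measure on $\tP^{-1}(h)$ that gives mass one to a fundamental domain. Each $w\in\mathcal P$, with product $\bar w\in H$, maps $\tilde\mu_h$ to $\tilde\mu_{h\bar w}$ for almost every $h$. By Fubini's theorem, for typical $h_1$ we have $\tilde\mu_{h_1vw}=\tilde\mu_{h_1}\cdot v\cdot w$ for almost all $(v,w)\in H^s\times H^u$. The right side is a continuous version of the family. By continuity, this version is invariant under $\mathcal P$ and $\Gamma$ at every point.

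Since $\mathcal P^c$ is transitive on each fiber, the measures $\tilde\mu_h$ have full support and no atoms. Orient the fibers by a generator of $\Gamma^c$. Let $Z_t$ move each point along its fiber by $\tilde\mu_h$-measure $t$. This flow commutes with $\Gamma$ and $\mathcal P$. For $x_0\in\tP^{-1}(e)$, the map
\begin{equation}\label{E:coord}
\R\times H^s\times H^u\to G,\qquad(t,v,w)\mapsto Z_t(x_0)\cdot v\cdot w,
\end{equation}
is a homeomorphism. In particular the flow is continuous.

\emph{A transitive nilpotent group.} Each coarse subgroup lies in $H^s$ or in $H^u$. The defining relations of $\hat H$ hold almost everywhere, by Proposition \ref{P:lift}. So they hold everywhere, and $\hat H$ acts on $G$ with the same image $G'$ as $\mathcal P$.

An element of $R_\chi$ preserves every fiber, together with its orientation and its measure. So it has the form $x\mapsto Z_{t(\Phi x)}(x)$, with $t:N\to\R$ continuous. It commutes with $H^s_a$ for $0\ne a\in\ker\chi$, so $t$ is constant by Lemma \ref{L:erg}. By Lemma \ref{L:pres}, the image of $\mathcal P^c$ lies in the flow $Z$. By transitivity it is the whole flow.

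So $G'$ is a central extension of $H$ by $\R$, and it acts simply transitively on $G$. Identify $G'$ with $G$ by $g\mapsto x_0\cdot g$. The group operations are continuous in the coordinates \eqref{E:coord}. By the theorem of Gleason, Montgomery and Zippin \cite{MZ}, $G'$ is a Lie group. It is nilpotent and simply connected.

The group $\Gamma$ commutes with the right translations of $G'$. So it acts by left translations, and is identified with a lattice in $G'$. By Mal'cev's theorem, this identification extends to an isomorphism $G\cong G'$. It is compatible with the projections to $H$, because this holds on $\Gamma$. The inverse of $g\mapsto x_0\cdot g$ is therefore a $\Gamma$-equivariant homeomorphism $\mathcal H:G\to G$ with $\pi\mathcal H=\tP$.

Every $\alpha^\bn$ with $\bn\in\Z^k$ preserves $W^s$ and $W^u$, and covers an affine map of $N$. So its lifts normalize the actions of $H^s$ and $H^u$, and hence normalize $G'$. A homeomorphism that normalizes the right translations is affine. Thus $\alpha_0=\mathcal H\alpha\mathcal H^{-1}$ is an affine action.

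\emph{H\"older regularity.} Let $s:H\to G$ be a smooth section of $\pi$, and put $\mathcal H_1(x)=x\,s(\pi(x)^{-1}\tP(x))$. This map is H\"older and equivariant, and $\pi\mathcal H_1=\tP$. So $\mathcal H=\mathcal H_1u$ for a continuous function $u:X_\Gamma\to G^c\cong\R$. Replacing $f$ by $f^2$, we may assume that $f_0=\mathcal Hf\mathcal H^{-1}$ commutes with translations by $G^c$. Then
\[
u(fx)u(x)^{-1}=\mathcal H_1(fx)^{-1}f_0(\mathcal H_1x),
\]
and the right side is H\"older. By Theorem \ref{T:Wil}, $u$ is H\"older, and so is $\mathcal H$.

For the inverse, note that the leafwise distance from $x$ to $x\cdot v$ is bounded for $v$ in the unit ball of $H^s$ or $H^u$. Given a small $v$, iterate $f^{\mp1}$ for a time comparable to $|\log|v||$, so that the image of $v$ stays in the unit ball. Uniform contraction then gives $d(x,x\cdot v)\le C|v|^{\theta'}$ for some $\theta'>0$.

The subgroups $H^s$ and $H^u$ generate $G'$. Let $j$ be the step of $G'$. Using iterated commutators, every element at distance $r\le1$ from $e$ is a product of a bounded number of elements of $H^s$ and $H^u$ of size $O(r^{1/j})$. Hence $\mathcal H^{-1}$ is H\"older.
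\end{proof}

\section{Proof of main theorems}\label{S:main}

\begin{proof}[Proof of Theorem \ref{T:A}]
If $G^c$ is trivial, apply Proposition \ref{P:DA} and Theorem \ref{T:RW}. Otherwise, Proposition \ref{P:conj} gives a bi-H\"older conjugacy to an affine action $\alpha_0$. This action is homotopic to $\alpha$, so it is higher rank. The map $f$ is accessible by Lemma \ref{L:acc}. The neutral space of $\alpha_0^{\bn_0}$ is the Lie algebra of $G^c$, which has dimension $1=\dim E^c$. By Theorem \ref{T:San}, the conjugacy is a $C^\infty$ diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:B}]
The line $[\mathfrak g,\mathfrak g]$ is central, and it is neutral for every automorphism that preserves $\Gamma$. So a hyperbolic element on $H_1$ gives \eqref{N}, and Theorem \ref{T:A} applies. Conversely, suppose that $\alpha$ is smoothly conjugate to an affine action. The neutral space of the partially hyperbolic element lies in its $1$-dimensional center, so it equals $[\mathfrak g,\mathfrak g]$. Hence this element is hyperbolic on $H_1$. The last statement follows from Lemma \ref{L:small}, since $\dim H_1(X_\Gamma,\R)=\dim X_\Gamma-1$.
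\end{proof}

\begin{proof}[Proof of Corollary \ref{C:C}]
The centralizer acts on $H_1$ through a group of units of the number field $\Q[f_*]$. The unit $f_*$ has infinite order, since otherwise all of $\mathfrak g$ would be neutral. If the group is not virtually cyclic, there is a $g$ in the centralizer such that $f_*$ and $g_*$ are multiplicatively independent. Then no non-trivial element of $\langle f,g\rangle\cong\Z^2$ has a root of unity as an eigenvalue on $H_1$. So this action is higher rank, and Theorem \ref{T:A} applies.
\end{proof}

\appendix

\section{Some auxiliary lemmas}

For a partition $\eta$ and a map $g$, we write $\eta_j=g^{-j}\eta$ and $\eta_i^j=\eta_i\vee\dots\vee\eta_j$.

\begin{lemma}\label{L:ent}
Let $g$ be a $C^\infty$ diffeomorphism of a closed manifold $M$, with an ergodic measure of entropy $h>0$. There is a measurable partition $\eta$, subordinate to the stable manifolds, such that the atoms $\eta_j(x)$ increase to the stable manifold of $x$ as $j\to\infty$, and the following holds. Let $\mathcal Z$ be an invariant $\sigma$-algebra in any invertible extension of the system.
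\begin{enumerate}[label=(\alph*)]
\item For every finite partition $\xi$ of $M$, $h(\xi\mid\mathcal Z)=\lim\frac1n\En(\xi_{-n}^{-1}\mid\eta\vee\mathcal Z)$.
\item If $h(\xi\mid\mathcal Z)=0$ for all such $\xi$, then $\eta\vee\mathcal Z$ separates the points of $M$ modulo null sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Ledrappier and Young \cite{LY} construct $\eta$ with the stated property of its atoms, such that $\eta_{-n}$ increases to the partition into points and $\En(\eta_{-1}\mid\eta)=h$.

Inside each atom of $\eta$, number the atoms of $\eta_{-1}$ in order of decreasing conditional measure. The $j$-th one has conditional measure at most $1/j$. So the logarithm of the label is integrable, and the labels define a partition of finite entropy. Join a translate of it with $\xi$ and with a finite generator. This gives a generator $\mathcal R\ge\xi$ of finite entropy with $\eta_{-1}\le\eta\vee\mathcal R_{-1}$.

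The partitions $\eta_j\vee\mathcal R_0^{j-1}$ increase to $\eta'=\eta\vee\mathcal R_0^\infty$, and
\[
nh=\En(\eta_{-n}\mid\eta)\le\En(\mathcal R_{-n}^{-1}\mid\eta)=\sum_{j=0}^{n-1}\En(\mathcal R_{-1}\mid\eta_j\vee\mathcal R_0^{j-1}).
\]
So $\En(\mathcal R_{-1}\mid\eta')\ge h$. Since $\eta'_{-1}=\eta'\vee\mathcal R_{-1}$, it follows that
\[
\En(\mathcal R_{-n}^{-1}\mid\eta')\ge nh=\En(\mathcal R_{-n}^{-1}\mid\mathcal R_0^\infty).
\]
Thus, given $\mathcal R_0^\infty$, the partition $\eta$ is independent of every $\mathcal R_{-n}^{-1}$. As $\mathcal R$ generates, $\eta\le\mathcal R_0^\infty$. Therefore
\[
\In(\xi_{-n}^{-1};\eta\mid\mathcal Z)\le\In(\mathcal R_{-n}^{-1};\mathcal R_0^\infty\mid\mathcal Z)=\En(\mathcal R_{-n}^{-1}\mid\mathcal Z)-nh(\mathcal R\mid\mathcal Z)=o(n).
\]
This proves (a). Under the hypothesis of (b),
\[
n\En(\eta_{-1}\mid\eta\vee\mathcal Z)=\En(\eta_{-n}\mid\eta\vee\mathcal Z)\le\En(\mathcal R_{-n}^{-1}\mid\mathcal Z)=o(n).
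\]
So $\eta_{-n}\le\eta\vee\mathcal Z$ for all $n$.
\end{proof}

\begin{lemma}\label{L:pres}
Let $\hat H$ and $R_\chi$ be as in Section \ref{S:extra}. For $0\ne a\in\ker\chi$, the group $R_\chi$ commutes with $H^s_a\le\hat H$. The kernel of $\hat H\to H$ is normally generated by the groups $R_\chi$.
\end{lemma}

\begin{proof}
For regular $b$ with direction close to $a$, on one side or the other, the group $H^s_b$ contains $H^\chi$ or $H^{-\chi}$, and contains $H^s_a$ as a normal subgroup. So in $\hat H$ the groups $H^{\pm\chi}$ normalize $H^s_a$, and act on it as they do in $H$. This proves the first claim.

Let $\check H$ be the quotient of $\hat H$ by the normal closure of all the $R_\chi$. Since $\rho$ has no zero exponent, $H^\chi H^{-\chi}$ is a subgroup of $H$. So any two coarse subgroups lie in a common subgroup of $H$, of the form $H^s_b$ or $H^\chi H^{-\chi}$, whose relations hold in $\check H$.

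Let $H^{(i)}$ be the lower central series of $H$. Let $\check H_i\le\check H$ be generated by the groups $H^\chi\cap H^{(i)}$. Computing in these common subgroups, we see that the commutator of a generator of $\check H$ and a generator of $\check H_i$ lies in $\check H_{i+1}$. So the $\check H_i$ form a central series, and $\check H_i/\check H_{i+1}$ is a quotient of
\[
\bigoplus_\chi(H^\chi\cap H^{(i)})/(H^\chi\cap H^{(i+1)})=H^{(i)}/H^{(i+1)}.
\]
Hence $\check H\to H$ is injective on each successive quotient, and so it is injective.
\end{proof}

\begin{lemma}\label{L:flat}
Suppose that $\Gamma^c\cong\Z$ is central in $\Gamma$ and contained in $[G,G]$. Then $\Gamma$ cannot act by homeomorphisms on a non-empty locally compact metrizable space $S$ in such a way that $\Gamma^c$ acts freely, properly and cocompactly.
\end{lemma}

\begin{proof}
Let $z$ generate $\Gamma^c$. A partition of unity gives a continuous $t:S\to\R$ with $t(zx)=t(x)+1$. For $\gamma\in\Gamma$, the function $t\circ\gamma-t$ descends to the compact space $S/\Gamma^c$. Since $\Gamma$ is amenable, it preserves a probability measure $\sigma$ on this space. Then $\gamma\mapsto\int(t\circ\gamma-t)\,d\sigma$ is a homomorphism $\Gamma\to\R$ that sends $z$ to $1$. But every such homomorphism extends to $G$, and so vanishes on $[G,G]$.
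\end{proof}

\begin{lemma}\label{L:small}
A higher rank action by automorphisms of $\mathbb T^d$ has a hyperbolic element if $d\le5$ or $d=7$.
\end{lemma}

\begin{proof}
By Remark \ref{R:plane}, the values of each eigencharacter $\zeta$ form a group of units of rank at least two. By Dirichlet's theorem, the field $F$ that they generate has degree at least three. The dimension $d$ is a sum of such degrees.

If no element is hyperbolic, then $|\zeta|\equiv1$ for some $\zeta$. Complex conjugation is then a non-trivial automorphism of $F$, with a real fixed field $F_0$. The values of $\zeta$ have norm one over $F_0$. The rank of the group of units of relative norm one is the number of infinite places of $F_0$ that split in $F$. This number is at most $[F_0:\Q]-1$, because the given real place does not split. So $[F:\Q]$ is even and at least $6$. It follows that $d=6$ or $d\ge8$.
\end{proof}

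\end{document}
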